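# The Lang–Vojta conjecture for complements of very general hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the geometric Lang–Vojta conjecture for the complement of a very general hypersurface of degree $d\ge n+2$ in any projective variety of dimension $n$. For $\mathbb P^n$ this is every degree in which the complement is of log general type. The central step is a bound on the Hilbert function of a variety attached to a sequence of counterexamples.

&nbsp;

Let $D$ be a normal crossing divisor in a smooth projective variety $X$. The complement $X\setminus D$ is of log general type if $K_X+D$ is big, and subvarieties that move in a family covering $X$ inherit this property. The geometric Lang–Vojta conjecture predicts that there is a single proper closed subset $\Sigma\subset X$ outside which *all* subvarieties inherit it. For curves it predicts more: there is an $\varepsilon>0$ such that
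$$2g(C)-2+|f^{-1}(D)|\ \ge\ \varepsilon\deg f \tag{0.1}$$
for every nonconstant map $f:C\to X$ from a smooth projective curve with $f(C)\not\subset D\cup\Sigma$ (see [CRY, Conj. 1.2]). The difficulty is one of uniformity. The offending subvarieties lie in countably many families, none of which covers $X$, and one must show that their union is not dense.

We prove both assertions when $X\subset\mathbb P^N$ is any projective variety of dimension $n$ and $D$ is cut out by a very general form $F$ of degree
$$d\ \ge\ n+2. \tag{0.2}$$
The precise statement is Theorem 7.1. For $X=\mathbb P^n$ the bound is optimal, since for $d\le n+1$ the complement is covered by lines that meet $D$ at most twice.

The proof is by contradiction. If the theorem fails, there is a sequence of offending families, each deforming with $F$, that eventually leaves every proper closed subset. We divide all degrees on each family by the degree of the family itself and pass to a limit. The equations whose coefficients have degree zero in the limit define a variety $Z$, which we call the *envelope*. It has finite degree, however complicated the subvarieties were. It is constructed in Section 2.

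To find equations of $Z$ we add a variable. If $P$ is a form of degree $d-j$, the complements of all the hypersurfaces $F+wP=0$ embed in the complement of the single hypersurface $F+zP=0$, where $z$ is a new variable of weight $j$. As $w$ varies, the offending subvarieties sweep out a subvariety of this larger space. The boundedness of Fano varieties prevents its log canonical class from being appreciably negative. In Section 4 this is converted into an upper bound on the Hilbert function of $Z$ in degree $j$.

At first only the weight $j=1$ may be available. But once some equations of $Z$ are known we can hold them fixed. This confines the construction to a variety of smaller dimension, on which larger weights are allowed. Section 5 applies the bound three times and concludes that $Z$ is a curve. The offending subvarieties then behave like points of large height on a hyperbolic curve of small height, and Section 6 rules this out.

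Section 1 collects the facts about log canonical classes that are needed, and Section 3 describes the varieties obtained by adding a variable. The main theorem is assembled in Section 7, together with a variant that allows much smaller $d$ when $X$ is far from being Fano. Section 8 gives examples, and the appendix proves a lemma of multilinear algebra.

Chen [Ch] and Pacienza and Rousseau [PR] proved (0.1) on $\mathbb P^n$ for $d\ge 2n+1$, and Chen, Riedl and Yeong [CRY] proved it for $d=2n$. Abe [A1], [A2] reached degrees above roughly $3n/2$; the bound in [A2] is $d>(3n+3)/2$. In that range he also identifies the exceptional set and gives explicit constants, which our method does not. Coskun and Riedl [CoR] obtained a similar range for the hypersurfaces themselves. Boundaries with at least $n+1$ components are treated by other methods in [CZ] and [GNSW].

Varying $F$ is the method of Clemens, Ein and Voisin [Cl], [E], [V], and the multiplier $P$ appears in [ClR]. Adding a variable of weight one is the Grassmannian technique of Riedl and Yang [RY]. Proposition 1.4 adapts a theorem of Hacon and Jiang [HJ], which builds on [LTT]. Heights on ultraproducts go back to Robinson and Roquette [RR]. Section 6 follows the approach of Grauert and Noguchi to the Mordell conjecture over function fields [G], [N]. Lou and Zhao [LZ] recently used a height inequality on a moving curve in a similar role for sextic threefolds.

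**Contents**

1. Log canonical classes
2. Limits of families
3. Adding a variable
4. The basic estimate
5. The dimension of the envelope
6. Envelopes of dimension one
7. The Lang–Vojta inequality
8. Examples

Appendix

## 1. Log canonical classes

This section fixes notation and proves a lower bound for the log canonical classes of subvarieties, valid outside a closed set.

Varieties are irreducible, quasi-projective and, unless otherwise stated, complex. Divisors have rational coefficients, pullback symbols are often omitted, and $A\succeq B$ means that $A-B$ is pseudo-effective. A point is *very general* if it is generic over a countable field of definition of the data at hand. Several very general choices are always made jointly, so each is very general relative to the others.

**Definition 1.1.** A *log model* of a variety $W$ is a smooth projective variety $\overline W$ with a simple normal crossing divisor $\partial W$ and a proper birational morphism from the *interior* $\overline W\setminus\partial W$ to $W$. We put $K^{\log}_W=K_{\overline W}+\partial W$.

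Let $L$ be a divisor on a projective variety to which $W$ maps. We use two standard facts.

(R) The condition $K^{\log}_W\succeq L$ does not depend on the log model. It implies $K^{\log}_{W'}\succeq L$ for every dominant, generically finite morphism $W'\to W$. This is the logarithmic ramification formula.

(S) Given a morphism $W\to T$, a log model of $W$ restricts to log models of the components of the general fibers, compatibly with $K^{\log}$. In a smooth projective family, a divisor that is pseudo-effective on the very general fiber is so on every fiber, by semicontinuity.

**Lemma 1.2.** *Let $e:W'\to W$ be dominant, let $W'\to T$ be a morphism, and let $\Phi$ be the component of its fiber through a general point. Suppose that $e|_\Phi$ is generically finite onto its image. If $K^{\log}_W\succeq L$, then $K^{\log}_\Phi\succeq L$.*

*Proof.* We may assume that $W'\to T$ is dominant. Cut $T$ by $\dim W'-\dim W$ general hyperplanes through the image of $\Phi$, and let $W''$ be the component of the preimage containing $\Phi$. Then $e|_{W''}$ is étale at the chosen point, so $K^{\log}_{W''}\succeq L$ by (R). Restrict to the fibers and apply (S). □

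We write $H$ for the hyperplane class of $\mathbb P^N$.

**Lemma 1.3.** *If $V\subset\mathbb P^N$ has dimension $v$, then $K^{\log}_V\succeq-(v+1)H$. If the closure of $V$ is not linear, then $K^{\log}_V\succeq -vH$.*

*Proof.* For the first statement, project $\overline V$ generically finitely onto $\mathbb P^v$. For the second, we show that $K_{\overline V}+vH$ has a section. When $v=1$ its space of sections has dimension $g-1+\deg V>0$. When $v\ge2$, Kawamata–Viehweg vanishing gives $H^1(K_{\overline V}+(v-1)H)=0$, so sections lift from a general hyperplane section. □

The next proof is that of [HJ], with a boundary added.

**Proposition 1.4.** *Let $L$ be an ample divisor on a log model $\overline W$ with $K^{\log}_W\succeq -L$. Then there is a proper closed subset of $\overline W$ containing every closed subvariety $Y$ of the interior for which $K^{\log}_Y\not\succeq-2L$.*

*Proof.* Fix a rational $0<\delta<1$ with $L-\delta\,\partial W$ ample, and let $Y$ be such a subvariety. Choose a general $\Theta\sim_{\mathbb Q}2L$ on $\overline Y$ with small coefficients, and put $\Gamma=(1-\delta)\partial Y+\Theta$. The pair $(\overline Y,\Gamma)$ is $\delta$-log canonical and $K_{\overline Y}+\Gamma$ is not pseudo-effective. By [BCHM, Cor. 1.3.3], a minimal model program for such a pair ends with a Mori fiber space $Y'\to T$. Its general fiber $(\Phi',\Gamma')$ is $\delta$-log canonical, and $-(K_{\Phi'}+\Gamma')$ is ample.

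By Birkar's theorem [B, Th. 1.1], the varieties of a given dimension that underlie such pairs form a bounded family. In particular $\operatorname{vol}(-K_{\Phi'})\le c$, where $c$ depends only on $\delta$ and $\dim W$.

Take a log model of $Y$ dominating both $\overline Y$ and $Y'$. Its general fiber over $T$ is a log model $\overline\Phi$ of a closed subvariety $\Phi\subset Y$. Since $\Theta$ is nef, the negativity lemma shows that its pullback is at most the pullback of its transform $\Theta'$ on $Y'$. Hence
$$\operatorname{vol}(2L|_{\overline\Phi})\le\operatorname{vol}(\Theta'|_{\Phi'})\le\operatorname{vol}(-K_{\Phi'})\le c .$$
The divisor $K_{\overline\Phi}+(1-\delta)\partial\Phi+2L$ is not pseudo-effective, because it pushes forward to $K_{\Phi'}+\Gamma'$. It equals
$$(K^{\log}_\Phi+L)+(L-\delta\,\partial W)+\delta(\partial W-\partial\Phi),$$
and the last two terms are pseudo-effective on $\overline\Phi$. Thus $K^{\log}_\Phi\not\succeq-L$.

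So the general point of $Y$ lies on a subvariety $\Phi$ of bounded degree with $K^{\log}_\Phi\not\succeq-L$. The closure of the set of all such $\Phi$ in the Chow variety has finitely many components. By Lemma 1.2, the family over none of these components dominates $\overline W$. The union of the images of these families is the required subset. □

## 2. Limits of families

We now formulate the property to be proved and describe what its failure produces.

Fix a locally closed subvariety $X\subset\mathbb P^N$ of dimension $n\ge1$ and a degree $d$. Let $S^j$ be the space of forms of degree $j$ on $\mathbb P^N$, and let $M^j_q\subset S^j$ consist of those vanishing at $q$. For $F\in S^d$ put $X_F=X\setminus\{F=0\}$.

**Definition 2.1.** A *family* consists of

- a smooth projective morphism $Y\to B$ of smooth varieties, with connected fibers of positive dimension and a relative simple normal crossing divisor $\Delta$, and
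- a smooth morphism $F:B\to S^d$ and a morphism $p:Y\to\mathbb P^N$,

such that $p$ makes each $(Y_b,\Delta_b)$ a log model of a closed subvariety of $X_{F(b)}$.

The pair $(X,d)$ is *pseudo-hyperbolic* if there are a rational $\varepsilon>0$ and a proper closed subset $\Sigma\subset S^d\times X$ with the following property. In every family with $(F,p)(Y\setminus\Delta)\not\subset\Sigma$, one has $K_{Y_b}+\Delta_b\succeq\varepsilon H$ for all $b$.

*From here through Section 6 we assume that $(X,d)$ is not pseudo-hyperbolic.*

For each pair $i=(\varepsilon,\Sigma)$ choose a family $Y_i\to B_i$ that violates the condition. By (S), $K_{Y_i}+\Delta_i-\varepsilon H$ is not pseudo-effective on the geometric generic fiber. Choose a linear functional $\alpha_i$ on the real Néron–Severi space of that fiber which is nonnegative on effective divisors and negative on this class. We evaluate $\alpha_i$ on divisors of $Y_i$ by restriction. Since $H$ is big on the fiber, we can normalize so that $\alpha_i(H)=1$.

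Fix an ultrafilter on the set of indices that contains every set $\{(\varepsilon',\Sigma'):\varepsilon'\le\varepsilon,\ \Sigma'\supset\Sigma\}$. Limits and the phrase "almost all $i$" refer to it. Thus
$$\lim\alpha_i(K_{Y_i}+\Delta_i)\le0. \tag{2.1}$$

A rational map $x=[x_0:\dots:x_m]$ from $Y_i$ to projective space is defined in codimension one, and has a height
$$h_i(x)=\alpha_i(x^*\mathcal O(1))=\sum_E\alpha_i(E)\max_a(-\operatorname{ord}_Ex_a),$$
where $E$ runs over the prime divisors of $Y_i$. Let $\mathbb K$ be the ultraproduct of the fields $\mathbb C(Y_i)$, with $\mathbb C$ embedded diagonally. A projective point $x$ over $\mathbb K$ is represented by rational maps $x_i$, and we put $h(x)=\lim h_i(x_i)\in[0,\infty]$. The height of $t\in\mathbb K$ is that of $[1:t]$.

**Lemma 2.2.** *The elements of finite height form a subfield of $\mathbb K$. Those of height zero form a subfield $\mathbb K_0$, which is algebraically closed in $\mathbb K$. A projective point has finite height, or height zero, exactly when it is defined over the corresponding subfield.*

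*Proof.* The heights of $s+t$ and $st$ are at most $h(s)+h(t)$, and $h(1/t)=h(t)$. If $x_0=1$, then $\max h(x_a)\le h(x)\le\sum h(x_a)$. By Gauss's lemma the height of the coefficient vector of a polynomial is additive under products. A root of a polynomial over $\mathbb K_0$ therefore has height zero. □

For a $\mathbb K$-point $x$ of a complex variety, let $\operatorname{Loc}(x)$ be the smallest closed complex subvariety containing it. Equivalently, $x_i(Y_i)$ lies in $\operatorname{Loc}(x)$, but not in any given proper closed subset of it, for almost all $i$. The structure maps of the families define points $F\in S^d\otimes\mathbb K_0$ and $p\in X(\mathbb K)$ with
$$h(p)=1,\qquad \operatorname{Loc}(F,p)=S^d\times X. \tag{2.2}$$

**Definition 2.3.** The *envelope* $Z$ is the Zariski closure of $p$ in $\mathbb P^N$ over $\mathbb K_0$. Let $I_j\subset S^j\otimes\mathbb K_0$ be the space of forms vanishing at $p$, and let $\varphi(j)$ be its codimension. We put $r=\dim Z$ and $k=\varphi(1)-1$.

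By Lemma 2.2 the envelope is geometrically integral, and $r\ge1$ because $h(p)=1$. It spans a linear space of dimension $k$ and has Hilbert function $\varphi$. Our upper bounds for $\varphi$ will be compared with the following classical lower bound.

**Lemma 2.4.** *Let $V$ be a projective variety of dimension at least $s\ge1$ over an algebraically closed field of characteristic zero, spanning $\mathbb P^k$. Its Hilbert function in degree $j$ is at least*
$$f_{s,k}(j)=\binom{j+s}{s}+(k-s)\binom{j+s-1}{s}.$$

*Proof.* The bound is nondecreasing in $s\le k$, so assume $\dim V=s$. A general hyperplane section is reduced, spans $\mathbb P^{k-1}$, and is irreducible if $s\ge2$. Its Hilbert function is at most the first difference of that of $V$. The first difference of $f_{s,k}$ is $f_{s-1,k-1}$. Induction now reduces us to a finite set spanning $\mathbb P^{k-1}$, which imposes at least $k$ conditions in each positive degree. □

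## 3. Adding a variable

Here we describe the spaces in which the deformations of a subvariety will be collected, and estimate their log canonical classes.

Let $0\le j\le d$ and $0\ne P\in S^{d-j}$. Define
$$\mathcal A_P=\{(q,[F]):q\in X,\ [F]\in S^d/PM^j_q,\ F(q)\ne0\},\qquad \mathcal B_P=S^d/PS^j .$$
The first space is open in a vector bundle over $X$, and it maps to the second. By sending $(q,[F+wP])$ to $(q,w(q))$, we identify the fiber over the class of $F$ with
$$X(F,P)=\{(q,z):q\in X,\ z\in\mathcal O(j)_q,\ F(q)+zP(q)\ne0\}.$$
For a closed subvariety $V\subset X$, let $V(F,P)$ be the part lying over $V$. Note that $V(F,1)$ is a $\mathbb G_m$-bundle over $V$, so its log canonical class is the pullback of $K^{\log}_V$.

A form $Q$ of degree $e\le j$ gives a map
$$X(F,PQ)\to X(F,P),\qquad (q,z')\mapsto(q,Q(q)z'), \tag{3.1}$$
which is an isomorphism where $Q\ne0$.

**Lemma 3.1.** *Let $\Phi\subset X(F,P)$ be a closed subvariety on which $z$ is not identically zero. Let $Q$ be a general form of degree $e\le j$, and let $\Phi'$ be the closure of the preimage of $\Phi\setminus\{Q=0\}$ under (3.1). If $K^{\log}_\Phi\succeq aH$, then $K^{\log}_{\Phi'}\succeq(a+e)H$.*

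*Proof.* By Bertini's theorem the divisor $\Gamma$ of $Q$ on $\overline\Phi$ is smooth, $\partial\Phi+\Gamma$ has simple normal crossings, and $z$ vanishes on no component of $\Gamma$. Choose a log model of $\Phi'$ with a birational morphism $\mu:\overline{\Phi'}\to\overline\Phi$, and write
$$K_{\overline{\Phi'}}=\mu^*(K^{\log}_\Phi+\Gamma)+\sum c_EE .$$
Every $c_E$ is at least $-1$.

Suppose that $E$ is not in $\partial\Phi'$. Then its image meets the interior of $\overline\Phi$. Also, $E$ is not the strict transform of a component of $\Gamma$, because $z'=z/Q$ would have a pole along it. A smooth variety with a smooth divisor is a canonical pair, so $c_E\ge0$. Hence $K^{\log}_{\Phi'}-\mu^*(K^{\log}_\Phi+\Gamma)$ is effective. □

Applying the lemma to $\Phi=V(F,1)$ gives the following.

**Corollary 3.2.** *If $K^{\log}_V\succeq-(d-j)H$, then $K^{\log}_{V(F,P)}\succeq0$ for each $F$ and general $P\in S^{d-j}$.*

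## 4. The basic estimate

We next bound $\varphi(j)$ by deforming $F$ in the directions $PS^j$ while some equations of the envelope are held fixed. The equations must be normalized so that fixing them imposes few conditions.

Suppose that $I_b\ne0$. Let $U\subset S^b$ be a complex subspace of dimension $\varphi(b)+1$ such that $U\otimes\mathbb K_0$ is transverse to $I_b$. The intersection of these two spaces is a point $y\in\mathbb P(U)(\mathbb K_0)$, which we call a *normalized equation* of degree $b$. Complex points are Zariski dense in the Grassmannian over $\mathbb K_0$, so the normalized equations are Zariski dense in $\mathbb P(I_b)$.

**Definition 4.1.** Let $y=(y_1,\dots,y_m)$ be a possibly empty list of normalized equations, with degrees $b_a$ and subspaces $U_a$. Put
$$\kappa=\sum_a(\varphi(b_a)-1),\qquad \Pi=\prod_a\mathbb P(U_a),$$
so that $\dim\Pi=\kappa+m$. Let $\mathcal Z$ be the locus of $(y,F,p)$ in $\Pi\times\{(F,q):q\in X_F\}$. For $0\ne P\in S^{d-j}$, let $W_P$ be the closure of the image of $\mathcal Z$ in $\Pi\times\mathcal A_P$. Let $\Phi_P$ be the component through a very general point of a fiber of
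$$W_P\to\Pi\times\mathcal B_P. \tag{4.1}$$

**Proposition 4.2.** *If $K^{\log}_{\Phi_P}\succeq0$, then $\varphi(j)\le n+\kappa$.*

*Proof.* Write $W=W_P$, and let $x\in W(\mathbb K)$ be the image of $(y,F,p)$, so that $\operatorname{Loc}(x)=W$. Let $\mathcal K_i\subset T_{Y_i}(-\log\Delta_i)$ be the subsheaf of vector fields killed by $dx_i$. At the generic point it consists of the vectors for which
$$\dot F=wP\ \text{ with }\ w\in S^j\otimes\mathbb C(Y_i),\qquad \dot p=0,\qquad w(p)=0,\qquad \dot y=0. \tag{4.2}$$
The forms $w$ that occur define a subsheaf $\mathcal N_i\subset S^j\otimes\mathcal O_{Y_i}$. In the limit they define a subspace $\mathcal N\subset S^j\otimes\mathbb K$ of forms vanishing at $p$. We will show that $\mathcal N$ has codimension at most $n+\kappa$ and is defined over $\mathbb K_0$. Then $\mathcal N\subset I_j\otimes\mathbb K$, and the proposition follows.

Consider the vectors that satisfy the first condition in (4.2). They map onto $S^j\otimes\mathbb C(Y_i)$, because $F:B_i\to S^d$ is smooth. The next two conditions have codimension at most $n+1$. Once $\dot p=0$, the relation $y_a(p)=0$ gives $\dot y_a(p)=0$. So $\dot y_a$ lies in $(U_a\cap M_p^{b_a})/\langle y_a\rangle$, which has dimension $\varphi(b_a)-1$. This makes at most $n+1+\kappa$ conditions in all. A nonzero vector tangent to the fibers of $Y_i\to B_i$ has $w=0$ and $\dot p\ne0$, so one of these conditions is absorbed by the kernel of the map to $S^j$. Hence $\operatorname{codim}\mathcal N\le n+\kappa$.

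It remains to estimate the height of $\mathcal N$. Choose a log model $\overline W$ on which (4.1) extends to a morphism to a projective completion of the base. Let $A$ be very ample on $\overline W$, and let $A_0$ be very ample on that completion. By Lemma 2.2,
$$\lambda=\lim\alpha_i(x_i^*A)<\infty,\qquad \lim\alpha_i(x_i^*A_0)=0,$$
since $p$ has finite height, and $y$ and $F$ are defined over $\mathbb K_0$.

Fix a rational $\delta>0$. By hypothesis $K^{\log}_W+\delta A$ is big on the general fibers of (4.1). So for large $c$ the ample divisor $L=\delta A+cA_0$ satisfies $K^{\log}_W\succeq-L$. Let $Y_i^+$ be the closure of $x_i(Y_i)$ in the interior of $\overline W$. Because $\operatorname{Loc}(x)=W$, Proposition 1.4 gives
$$K^{\log}_{Y_i^+}\succeq-2L \tag{4.3}$$
for almost all $i$.

Let $\psi$ be the dominant rational map from $Y_i$ to a log model of $Y^+_i$. At the generic point of a prime divisor not in $\Delta_i$, the map $x_i$ is regular with values in $W$, because $\Pi$ is projective. By the valuative criterion, $\psi$ sends that point into the interior. Thus, outside a set of codimension two, we have a generically surjective map
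$$d\psi:\ T_{Y_i}(-\log\Delta_i)\to\psi^*T_{\overline{Y_i^+}}(-\log\partial Y_i^+)$$
with kernel $\mathcal K_i$. Taking determinants,
$$c_1(\mathcal K_i)=-(K_{Y_i}+\Delta_i)+\psi^*K^{\log}_{Y_i^+}+(\text{an effective divisor}).$$
The functional $\alpha_i\circ\psi^*$ is nonnegative on effective divisors, and hence on pseudo-effective ones. So (4.3) gives
$$-\alpha_i(c_1(\mathcal K_i))\ \le\ \alpha_i(K_{Y_i}+\Delta_i)+2\alpha_i(x_i^*L). \tag{4.4}$$

Now restrict to the generic fiber of $Y_i\to B_i$. Since $\mathcal K_i$ contains no nonzero vector tangent to that fiber, it embeds in the pullback of $T_{B_i}$, which is trivial. A subsheaf of a trivial bundle has $-c_1$ effective. Applying this to the kernel of $\mathcal K_i\to\mathcal N_i$ gives $\alpha_i(c_1(\mathcal N_i))\ge\alpha_i(c_1(\mathcal K_i))$.

The Plücker point of $\mathcal N_i$ has height at most $-\alpha_i(c_1(\mathcal N_i))$. By (4.4) and (2.1), the Plücker point of $\mathcal N$ therefore has height at most $2\delta\lambda$. Neither $\mathcal N$ nor $\lambda$ depends on $\delta$, so this height is zero, and $\mathcal N$ is defined over $\mathbb K_0$. □

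## 5. The dimension of the envelope

The aim of this section is the following statement.

**Proposition 5.1.** *Suppose that $d\ge n+2$, and that either $X=\mathbb P^N$ or $X$ is projective and not linear. Then $r=1$.*

We apply Proposition 4.2 to three lists of equations.

Step 1: the empty list.

Step 2: one linear equation, when $X=\mathbb P^N$.

Step 3: as many linear and quadratic equations as will lower the dimension.

In the first two steps $\Phi_P$ can be identified. In the third it cannot, and its log canonical class is estimated by induction.

*Step 1.* For the empty list, (2.2) shows that $W_P=\mathcal A_P$, so $\Phi_P=X(F,P)$. Take $P$ very general. Corollary 3.2 and Proposition 4.2 give the next lemma, for any $X$ and $d$.

**Lemma 5.2.** *If $1\le j\le d$ and $K^{\log}_X\succeq-(d-j)H$, then $\varphi(j)\le n$.*

For the rest of the section assume the hypotheses of Proposition 5.1. By Lemma 1.3,
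$$k+1=\varphi(1)\le n, \tag{5.1}$$
and $\varphi(2)\le n$ if $X$ is not linear.

*Step 2.* For projective space, a bound in degree two requires holding a hyperplane fixed.

**Lemma 5.3.** *In all cases $\varphi(2)\le n+k$.*

*Proof.* We may assume that $X=\mathbb P^n=\mathbb P^N$. Let $G=GL(S^1)$. In this case we choose the families of Section 2 to be invariant, by replacing $Y_i\to B_i$ with $G\times Y_i\to G\times B_i$ and $(F,p)$ with $(gF,gp)$. Left translation by $g\in G$ then induces an automorphism of $\mathbb K$ that preserves heights and takes $(F,p)$ to $(gF,gp)$. It therefore takes $I_1$ to $gI_1$.

By (5.1) there is a normalized linear equation $y\in\mathbb P(U)$, with $\dim U=k+2$ and $\kappa=k$. If $g$ lies in the stabilizer $G_U$ of $U$, the automorphism takes $y$ to $gy$. Hence $\mathcal Z$ is $G_U$-invariant. In particular it dominates the incidence variety
$$J=\{(y,q)\in\mathbb P(U)\times\mathbb P^n:y(q)=0\},$$
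on which $G_U$ has a dense orbit.

Let $\zeta=(y_0,F_0,q)$ be a very general complex point of $\mathcal Z$. Let $T\subset S^d$ be the space of those $\tau$ for which $(0,\tau,0)$ is tangent to $\mathcal Z$ at $\zeta$. By (2.2), every $\tau\in S^d$ occurs in a tangent vector $(u,\tau,0)$, and necessarily $u\in U\cap M^1_q$.

Choose a constant vector field $\partial$ on $\mathbb C^{n+1}$ with $\partial y_0=1$. The derivation $u\partial$ lies in the Lie algebra of $G_U$ and fixes $q$. So $(u,u\,\partial F_0,0)$ is also tangent to $\mathcal Z$. Subtracting, we find
$$T+(U\cap M^1_q)\cdot\partial F_0=S^d .$$

Thus $S^d/T$ has dimension at most $k+1\le d-1$, and multiplication by $P'=\partial F_0$ maps $M^1_q$ onto it. The maximal minors of this multiplication map are forms of degree at most $d-1$ in $P'\in S^{d-1}$. By Lemma A.1 the map is also onto for some $P'=\ell P$ with $\ell$ linear. Since $\ell M^1_q\subset M^2_q$, it follows that
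$$T+PM^2_q=S^d$$
for general $P\in S^{d-2}$.

Hence $W_P$ is the whole preimage of $J$ in $\Pi\times\mathcal A_P$. So $\Phi_P=\Lambda(F_0,P)$, where $\Lambda$ is the hyperplane $y_0=0$. As $K_\Lambda=-nH$ and $d-2\ge n$, Corollary 3.2 and Proposition 4.2 apply with $j=2$. □

*Step 3.* Work over an algebraic closure of $\mathbb K$, and let $v$ be the dimension at $p$ of the zero set of $I_2$. A $v$-dimensional component through $p$ is defined over the algebraic closure of $\mathbb K_0$, so it contains $Z$. It has the same span as $Z$ and lies on the same quadrics. Thus $r\le v\le k$, and Lemmas 2.4 and 5.3 give $f_{v,k}(2)\le n+k$. That is,
$$n\ \ge\ vk+1-\tfrac12v(v-1). \tag{5.2}$$
Since $k\geq v$, this implies $n\ge2v$.

Choose successively $n-k$ normalized equations of degree one, and then $k-v$ of degree two. Because normalized equations are dense, we can choose each one so that it cuts every current component through $p$ that is not in the zero set of $I_1$, respectively $I_2$. The resulting list $y$ has $m=n-v$ members, and
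$$\dim_p\,(X\cap\{y=0\})\le v,\qquad \kappa\le k(n-k)+(k-v)(n+k-1). \tag{5.3}$$

**Lemma 5.4.** *If $r\ge2$, then $\varphi(d-2v+1)\le n+\kappa$.*

*Proof.* Put $e=2v-1$ and $j=d-e$, and suppose that $\varphi(j)>n+\kappa$. Choose very general linear forms $\ell_1,\dots,\ell_e$ and a very general point $\zeta=(y_0,F_0,q)$ of $\mathcal Z$. For $0\le s\le e$ put $P_s=\ell_1\cdots\ell_s$. Let $\Phi_s\subset X(F_0,P_s)$ be the variety $\Phi_{P_s}$ through the image $(q,0)$ of $\zeta$. We will show that $K^{\log}_{\Phi_e}\succeq0$, which contradicts Proposition 4.2.

(i) *The coordinate $z$ is not identically zero on any $\Phi_s$.* By (3.1) it is enough to treat $s=e$. The variety $\operatorname{Loc}(y,F)$ dominates $S^d$. Its tangent space at the $\mathbb K_0$-point $(y,F)$ therefore has codimension at most
$$\dim\Pi\le n+\kappa<\varphi(j)$$
in that of $\Pi\times S^d$. So it contains a vector $(0,wP_e)$ with $w\in S^j\otimes\mathbb K_0$ and $w\notin I_j$, that is, with $w(p)\ne0$.

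The existence of such a $w$ is a property of the generic point of $\mathcal Z$, so it also holds at $\zeta$. By generic smoothness the vector lifts to a tangent vector of $\mathcal Z$ at $\zeta$. That vector is tangent to the fiber over $\Pi\times\mathcal B_{P_e}$, and the derivative of $z$ along it is $w(q)\neq0$.

(ii) *We have $\dim\Phi_e\ge3$.* The general fibers of $\mathcal Z\to\operatorname{Loc}(y,F)$ have dimension at least $r$, because $\mathbb C(y,F)\subset\mathbb K_0$. The component through $\zeta$ embeds in $\Phi_e\cap\{z=0\}$. By (i), $\dim\Phi_e\ge r+1$.

(iii) *We have $\dim\Phi_0\le v+1$ and $K^{\log}_{\Phi_0}\succeq-(v+1)H$.* Let $V$ be the closure of the image of $\Phi_0$ in $X$. It contains $q$ and lies in $\{y_0=0\}$. So $\dim V\le v$, by (5.3) and the semicontinuity of fiber dimension. Either $\Phi_0=V(F_0,1)$ or $\Phi_0$ is generically finite over $V$. In both cases the claim follows from Lemma 1.3 and (R).

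(iv) *If $K^{\log}_{\Phi_s}\succeq aH$, then $K^{\log}_{\Phi_{s+1}}\succeq aH$. If moreover $\dim\Phi_{s+1}=\dim\Phi_s$, then $K^{\log}_{\Phi_{s+1}}\succeq(a+1)H$.* The map (3.1) takes $\Phi_{s+1}$ birationally onto a subvariety of $\Phi_s$. The map $W_{P_{s+1}}\to W_{P_s}$ is dominant and $\zeta$ is very general. So the component of the preimage of $\Phi_s$ through the image of $\zeta$ dominates $\Phi_s$. Moreover, $\Phi_{s+1}$ is a component of a very general fiber of its map to $\Pi\times\mathcal B_{P_{s+1}}$. Lemma 1.2 gives the first statement.

If the dimensions are equal, then $\Phi_{s+1}$ is the variety $\Phi'$ of Lemma 3.1, with $\Phi=\Phi_s$ and $Q=\ell_{s+1}$. That lemma applies by (i), since $\Phi_s$ and $F_0$ do not depend on $\ell_{s+1}$. This gives the second statement.

The dimensions of the $\Phi_s$ do not increase. By (ii) and (iii) they drop at no more than $v-2$ of the $2v-1$ steps. So they stay the same at $v+1$ steps or more, and (iii) and (iv) give $K^{\log}_{\Phi_e}\succeq0$. □

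*Proof of Proposition 5.1.* Suppose that $r\ge2$, so that $2\le v\le k$. Put $j_0=n-2v+3$. Then $3\le j_0\le d-2v+1$, and Lemma 2.4 gives
$$\varphi(d-2v+1)\ \ge\ f_{2,k}(j_0)=(k-1)\frac{j_0(j_0+1)}2+j_0+1\ \ge\ (2k-1)j_0+1 .$$
Combining this with (5.3) and expanding,
$$\varphi(d-2v+1)-(n+\kappa)\ \ge\ (v-2)(n-3k+1)+k .$$
If $v=2$, the right side is $k$. If $v\ge3$, then (5.2) gives
$$n-3k+2\ \ge\ (v-3)\left(k-\tfrac{v+2}{2}\right)\ \ge\ 0,$$
so the right side is at least $k-v+2$. In both cases it is positive, contrary to Lemma 5.4. □

## 6. Envelopes of dimension one

If the envelope is a curve, then $p$ is a point of height one on a curve defined over a field of height zero. By (2.1) its logarithmic discriminant is negligible. We show that this cannot happen.

**Proposition 6.1.** *If $K^{\log}_X\succeq-(d-1)H$, then $r\ne1$.*

*Proof.* Suppose that $r=1$, and spread out the normalization of $Z$. We obtain

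- a smooth affine variety $T$ with $\mathbb C[T]=\mathbb C[t_1,\dots,t_s]\subset\mathbb K_0$ containing the coefficients of $F$,
- a smooth projective family of connected curves $\pi:\mathcal C\to T$, and
- a map $\mathcal C\to\mathbb P^N$ that is birational onto its image on each fiber.

After shrinking $T$, the points of the curves $\mathcal C_t$ that do not map into $X_{F(t)}$ form a divisor $D$, étale over $T$. The point $p$ lifts to $x\in\mathcal C(\mathbb K)$ with $\operatorname{Loc}(x)=\mathcal C$.

For general $F$, Bertini's theorem gives $K^{\log}_{X_F}=K^{\log}_X+dH\succeq H$. By (2.2) the curves $\mathcal C_t\setminus D_t$ lying over this $F$ sweep out a dense subset of $X_F$. So by Lemma 1.2 the line bundle $\omega=K_{\mathcal C/T}+D$ has positive degree on the fibers.

Shrink $T$ so that $\mathcal V=\pi_*T_{\mathcal C}(-\log D)$ commutes with base change and is a subbundle of $T_T$. It is the kernel of the Kodaira–Spencer map. Let $\mathcal E\subset\Omega_{\mathcal C}(\log D)$ be the annihilator of $\pi^*\mathcal V$. On each fiber there is an exact sequence
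$$0\to\omega^{-1}\to\mathcal E^*\to\mathcal O^{\oplus c}\to0,\qquad\text{with } H^0(\mathcal E^*)=0. \tag{6.1}$$
A subbundle of $\mathcal E^*$ that contains $\omega^{-1}$ has negative degree. Any other nonzero subbundle injects into $\mathcal O^{\oplus c}$. It too has negative degree, since otherwise it would be trivial and would have sections. Thus every nonzero quotient bundle of $\mathcal E$ has positive degree. On a complex curve this is equivalent to ampleness [Ha, Th. 2.4], so $\mathcal E$ is $\pi$-ample.

Let $m$ be the generic rank of $x_i^*\mathcal E\to\Omega_{Y_i}$ for almost all $i$. Suppose first that $m=0$. Let $\mu$ be the map that sends $q\in\mathcal C_t\setminus D_t$ to the point $(\mathcal C_t,D_t,q)$ of the coarse moduli space. The flows of sections of $\mathcal V$ are isomorphisms of pointed fibers, so $\mu$ is constant along $\pi^*\mathcal V$. Hence $\mu\circ x_i$ is constant, and $\mu(x)$ has height zero. The map $(\pi,\mu)$ is quasi-finite because $\operatorname{Aut}(\mathcal C_t,D_t)$ is finite. So $x$ is algebraic over $\mathbb K_0$. By Lemma 2.2 this contradicts $h(p)=1$.

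Thus $m>0$, and $\Lambda^m\mathcal E$ is $\pi$-ample. Choose $a\ge1$ and finitely many sections $\sigma$ that generate $\operatorname{Sym}^a(\Lambda^m\mathcal E)(-H)$. Let $\Gamma_i$ be the sum of the polar divisors of $t_1,\dots,t_s$ on $Y_i$. Then $\lim\alpha_i(\Gamma_i)=0$.

Regard the $\sigma$ as logarithmic tensors on a log model of $\mathcal C\setminus D$ that contains $\mathcal C$. Their poles are bounded by a multiple of those of the $t_l$. Every prime divisor of $Y_i$ that maps into the boundary of this model lies in $\Delta_i$ or in $\Gamma_i$. Hence the $x_i^*\sigma$ are sections of
$$\operatorname{Sym}^a\!\big(\Omega^m_{Y_i}(\log\Delta_i)\big)(-H+c_1\Gamma_i),$$
with $c_1$ independent of $i$.

By (6.1), $\Omega_{\mathcal C}$ is generically spanned by $\mathcal E$ and the $dt_l$. Since $p$ is generically finite on the fibers of $Y_i\to B_i$, it follows that $\Omega_{Y_i}$ is generically spanned by $x_i^*\mathcal E$, the $dt_l$, and forms pulled back from $B_i$. So there is a wedge product $\theta$ of $\dim Y_i-m$ forms of the last two kinds with $\theta\wedge x_i^*\Lambda^m\mathcal E\ne0$. On the generic fiber its poles are bounded by $2\Gamma_i$.

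Wedging each of the $a$ factors of a suitable $x_i^*\sigma$ with $\theta$ gives a nonzero section, on the generic fiber, of
$$a(K_{Y_i}+\Delta_i)-H+(c_1+2a)\Gamma_i .$$
Therefore
$$1\le a\,\alpha_i(K_{Y_i}+\Delta_i)+(c_1+2a)\,\alpha_i(\Gamma_i)$$
for almost all $i$. In the limit this contradicts (2.1). □

## 7. The Lang–Vojta inequality

We now drop the assumption made in Section 2 and combine the last two sections.

**Theorem 7.1.** *Let $X\subset\mathbb P^N$ be a locally closed subvariety of dimension $n\ge1$. Suppose that either*

(a) *$d\ge n+2$, or*

(b) *$K^{\log}_X+(d-j)H\succeq0$ for an integer $1\le j\le d$ with $\binom{j+2}2>n$.*

*Then there is an $\varepsilon>0$ with the following property. For very general $F\in S^d$ there is a proper closed subset $\Sigma_F\subset X$ such that*
$$K^{\log}_Y\ \succeq\ \varepsilon H$$
*for every closed subvariety $Y\subset X_F$ of positive dimension not contained in $\Sigma_F$. In particular, every such $Y$ is of log general type.*

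*Proof.* In case (a), (R) allows us to replace $X$ by its closure. If the closure is linear we may take $N=n$.

Suppose that $(X,d)$ is not pseudo-hyperbolic, and form the envelope. In case (a), $r=1$ by Proposition 5.1. In case (b), Lemma 5.2 gives $\varphi(j)\le n<\binom{j+2}2$, so $r=1$ by Lemma 2.4. In both cases $K^{\log}_X\succeq-(d-1)H$, by Lemma 1.3 or by hypothesis. This contradicts Proposition 6.1. So there are $\varepsilon$ and $\Sigma$ as in Definition 2.1, and the fiber $\Sigma_F$ is a proper subset of $X$ for general $F$.

The pairs $(F,Y)$ with $Y\subset X_F$ a closed subvariety of positive dimension are parametrized by countably many varieties, obtained from the Hilbert scheme. Stratify these and pass to étale covers, so that the subvarieties have simultaneous log models and each stratum is either smooth over $S^d$ or does not dominate it. A very general $F$ avoids the images of the strata of the second kind. Every $Y\subset X_F$ then occurs in a family in the sense of Definition 2.1, and the inequality follows. The last statement holds because $H$ is big on $\overline Y$. □

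Applying (R) to a map onto a curve $Y$ gives the inequality (0.1).

**Corollary 7.2.** *In the situation of Theorem 7.1, let $C$ be a smooth projective curve of genus $g$, and let $R\subset C$ be finite. Every nonconstant map $f:C\setminus R\to X_F$ whose image is not in $\Sigma_F$ satisfies*
$$2g-2+|R|\ \ge\ \varepsilon\deg f^*H .$$

## 8. Examples

We end with three cases in which Theorem 7.1 takes a concrete form. The first shows that the bound (0.2) cannot be lowered.

**Example 8.1.** *Projective space.*

For smooth $D\subset\mathbb P^n$, the divisor $K_{\mathbb P^n}+D$ is big exactly when $d\ge n+2$. So Theorem 7.1 proves the conjecture for very general $D$ in every degree to which it applies.

Suppose instead that $d\le n+1$ and $u\notin D$, and let $\partial_u$ be the derivative in the direction $u$. The $d-1\le n$ forms $F,\partial_uF,\dots,\partial_u^{d-2}F$ have a common zero $q\ne u$. The line through $u$ and $q$ has contact at least $d-1$ with $D$ at $q$, so it meets $D$ in at most two points. These lines violate (0.1) and cover the complement.

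**Example 8.2.** *Values of a general form at polynomials.*

Let $F$ be a very general form of degree $d\ge n+2$ in $n+1$ variables. Let $x_0,\dots,x_n\in\mathbb C[t]$ have no common zero and maximal degree $e\ge1$. Suppose that the curve they parametrize lies neither in $\Sigma_F$ nor in $\{F=0\}$. Apply Corollary 7.2 with $R$ consisting of $\infty$ and the roots of $F(x_0(t),\dots,x_n(t))$. It shows that this polynomial has at least $\varepsilon e+1$ distinct roots. In particular it is not constant, and it is not an $m$-th power for any $m\ge d/\varepsilon$.

**Example 8.3.** *Small degrees and reducible boundaries.*

If $K^{\log}_X$ is pseudo-effective, case (b) applies with $j=d$ as soon as $(d+1)(d+2)>2n$. A very general hyperplane section therefore suffices on a surface, and a very general quadric section suffices when $n\le5$.

Similarly, let $D_0\subset\mathbb P^n$ be any simple normal crossing divisor of degree $d_0$, and take $X=\mathbb P^n\setminus D_0$. The conjecture then holds for the complement of $D_0+D$ whenever $D$ is very general of degree at least $\max(0,n+1-d_0)+\sqrt{2n}$.

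## Appendix

In Step 2 of Section 5, a form of degree $d-1$ was replaced by one with a linear factor. The following lemma justifies this. Its proof is the $\mathfrak{sl}_2$ argument used by Ikenmeyer [I] for McKay's theorem on the Foulkes conjecture.

**Lemma A.1.** *Let $\Theta$ be a nonzero homogeneous polynomial of degree $m\le a$ on $S^a$, where $a\ge1$. Then $\Theta(\ell P)\ne0$ for some $\ell\in S^1$ and $P\in S^{a-1}$.*

*Proof.* Write $\Theta$ also for the associated symmetric multilinear form. Powers of linear forms span $S^a$, so
$$\theta(u_1,\dots,u_m)=\Theta(u_1^a,\dots,u_m^a)$$
is a nonzero polynomial in $u_1,\dots,u_m\in S^1$.

Introduce a further variable $\ell\in S^1$, and let $D_s$ be the derivative with respect to $u_s$ in the direction $\ell$. Together with the derivative with respect to $\ell$ in the direction $u_s$, it generates a locally finite action of $\mathfrak{sl}_2$ on polynomials. The weight is $\deg_\ell-\deg_{u_s}$, and $D_s$ is the raising operator. Hence $D_s$ is injective in negative weights.

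The polynomial $D_{s-1}\cdots D_1\theta$ has weight $s-1-a<0$. By induction,
$$0\ne D_m\cdots D_1\theta=a^m\,\Theta(\ell u_1^{a-1},\dots,\ell u_m^{a-1}).$$
If $\Theta(\ell P)$ vanished identically, so would its polarization in $P$, and the right side would be zero. □
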